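\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Pf}{\noindent{\em Proof}. }
\newcommand{\EPf}{\hbox{}\hfill$\Box$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\re}{\mathrm{Re}\,}
\title{Holomorphic symplectic structures on Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Oka principle for holomorphic symplectic forms. On a Stein manifold $X$, every nondegenerate $(2,0)$-form is homotopic to a holomorphic symplectic form in any prescribed class of $H^2(X,\C)$. This holds in families and with approximation, and neither $X$ nor its complex structure is changed. The form is first built as a complex valued symplectic structure on real handles. It is then spread over $X$ by a Runge theorem: a symplectic form near a compact convex set in $\C^{2n}$ is a limit of entire symplectic forms. In particular, a Stein fourfold has a holomorphic symplectic form if and only if its canonical bundle is trivial.
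\end{abstract}

\section{Introduction}

Gromov proved that on an open manifold every nondegenerate 2-form is homotopic to a symplectic form in a prescribed cohomology class (see \cite{G,EM}). In complex geometry the role of open manifolds is played by Stein manifolds, and one may ask whether the same holds for holomorphic symplectic forms. The smooth proof has two steps. One constructs the form near a skeleton, and then one compresses the manifold into that neighborhood. Holomorphic maps cannot perform the second step.

The first step does have a holomorphic version. Forstneri\v c \cite{F3} showed that a formal complex contact structure on a Stein manifold $X$ can be made holomorphic on a Stein domain diffeotopic to $X$. Giraldo and S\'anchez Arellano \cite{GS} proved local h-principles of this kind for a class of relations which includes complex conformal symplectic structures (compare also \cite{CE}). The solutions live on a neighborhood of a skeleton whose size is not controlled. As explained in \cite{F1,F3}, what is needed to reach all of $X$ is a Runge theorem on convex sets. For a symplectic form the difficulty is that a polynomial approximation degenerates along a hypersurface, and a general hypersurface cannot be avoided by a Fatou--Bieberbach domain.

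In this work we answer the question. Let $X$ be a Stein manifold of even dimension and $a\in H^2(X,\C)$. We prove that \emph{the inclusion of the space of holomorphic symplectic forms of class $a$ into the space of nondegenerate continuous $(2,0)$-forms is a weak homotopy equivalence} (Corollary \ref{cor:whe}). We also prove the Runge theorem on which this rests (Theorem \ref{thm:runge}). The Runge theorem is elementary in dimension two. In dimension four and higher both results are, to our knowledge, new.

Our first step resembles the idea used by Falbel and Veloso \cite{FV} to define flag structures. One puts a complex geometry on the complexified tangent bundle of a real manifold. Its models are totally real immersions, so it acquires a flexibility which the real forms of the geometry lack. For symplectic forms, a similar flexibility takes care of the topology of $X$. The rest of the paper passes from real submanifolds to the whole complex manifold.

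We now describe the sections. In section \ref{sec:def} we define complex symplectic structures on real manifolds and check that convex integration applies to them. The argument is the one used in \cite{F3,GS}.

In section \ref{sec:rank} we approximate closed 2-forms of maximal rank in odd dimension. Here the degeneracy set can be taken of codimension at least two. We avoid it as in \cite{F1}, using Anders\'en--Lempert theory with parameters \cite{AL,FR,Ku} and a bracket identity from \cite{KK}.

Sections \ref{sec:model} and \ref{sec:runge} contain the main construction. We first show that a symplectic form is a limit of forms on large balls near each of its complex hyperplane slices (Proposition \ref{prop:slice}). For this we find a model whose Pfaffian has degree one in the transverse variable. The model uses Gromov's device for underdetermined linear equations \cite[2.3.8]{G} and the parametrization of the complement of a graph due to Buzzard and Lu \cite{BL}. We then cut the region beyond a face of a polytope into slabs and put one model on each slab. A noncritical function of one variable, obtained as in \cite{GN}, sends the walls between the slabs back to the face, where all the models agree. The pieces are glued by Moser's method \cite{M} and the splitting lemma of \cite{F1}. Related reductions of approximation problems, for maps rather than forms, appear in \cite{Ks,AF,ADGWX}.

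In section \ref{sec:oka} we prove the Oka principle (Theorem \ref{thm:main}), following the exhaustion scheme of \cite{F1,F3}. The last section turns it into criteria in terms of Chern classes. The forms we obtain are transcendental, and we make no claim about algebraic ones.

\section{Complex symplectic structures}\label{sec:def}

Let $X$ be a complex manifold of dimension $2n$.

\begin{dfn}
An almost symplectic form on $X$ is a continuous $(2,0)$-form $\sigma$ such that $\sigma^n$ has no zeros. It is symplectic if it is also holomorphic and closed.
\end{dfn}

Throughout, $P=[0,1]^N\subset\C^N$ with $N\geq0$, and $Q\subset P$ is a union of faces, possibly empty. A \emph{family} depends continuously on $p\in P$ and has a domain independent of $p$. We usually omit $p$, and $d$ never differentiates in $p$. ``Near $C$'' means on a neighborhood of $C$. When a sequence is defined or converges near $C$, the neighborhood is the same for all terms, convergence is uniform in $p$, and finitely many terms may be discarded. We write $\B_k$ for the closed ball of radius $k$ about the origin.

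\subsection{Structures on real manifolds}

\begin{dfn}
A complex symplectic structure on a real manifold $M$ of dimension $2n$ is a closed complex valued 2-form which is nondegenerate on $TM\otimes\C$.
\end{dfn}

Real symplectic forms are special cases. If $\phi:M\to X$ is a totally real immersion, so that $\phi_*:TM\otimes\C\to TX$ is an isomorphism on fibers, then a symplectic form on $X$ pulls back to a complex symplectic structure on $M$. For instance, the Whitney immersion $S^{2n}\to\C^{2n}$ gives one on every even dimensional sphere. We need this flexibility in the following form.

\begin{prop}\label{prop:real}
Let $W\subset\R^{2n}$ be open, $F\subset W$ closed and $Z=(P\times F)\cup(Q\times W)$. Let $\sigma$ be a family of nondegenerate complex 2-forms on $W$. Suppose that $\sigma=d\lambda^0$ near $Z$, for a family $\lambda^0$ of smooth complex 1-forms. Then there is a family $\lambda$ of smooth complex 1-forms on $W$, equal to $\lambda^0$ near $Z$, such that $d\lambda$ is homotopic to $\sigma$ through nondegenerate forms, by a homotopy fixed near $Z$.
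\end{prop}

Here families of 1-forms are continuous in the $C^1$ topology.

\medskip
\Pf
The condition $(d\lambda)^n\neq0$ is an open relation of first order. Let $\xi$ be a real covector. On the principal subspace of 1-jets associated to $\xi$, the value of $d\lambda$ is $\omega+\xi\wedge c$, where $\omega$ is fixed and $c$ is an arbitrary complex covector. The expression
$$
(\omega+\xi\wedge c)^n=\omega^n+n\,\omega^{n-1}\wedge\xi\wedge c
$$
is complex affine in $c$. The set where it is nonzero is therefore empty, or the whole space, or the complement of a complex hyperplane. Thus the relation is ample. The map from 1-jets to values of $d\lambda$ is affine and onto, so $\sigma$ lifts to a formal solution which is the 1-jet of $\lambda^0$ near $Z$. Open ample relations of first order satisfy the parametric and relative h-principle (\cite[2.4]{G}, \cite[18.4]{EM}), and this is the assertion.
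\EPf

\section{Vertical automorphisms and forms of maximal rank}\label{sec:rank}

We use coordinates $(p,x)$ on $\C^N\times\C^m$. A map is \emph{vertical} if it preserves $p$, and a vector field is vertical if it is tangent to $\C^m$. We use the following basic fact of Anders\'en--Lempert theory (\cite{FR,V}, see \cite[4.8--4.10]{F2}).

\begin{thm}\label{thm:flows}
Let $\mathfrak g$ be the Lie algebra generated by a set $\mathcal G$ of complete holomorphic vector fields on a Euclidean space. Let $Y_t$, $t\in[0,1]$, be a continuous path of holomorphic vector fields on an open set $U$, each a locally uniform limit of elements of $\mathfrak g$. Suppose that the flow of $Y_t$ starting from a compact set $C\subset U$ exists up to time one. Then its time one map is a uniform limit on $C$ of compositions of flows of elements of $\mathcal G$.
\end{thm}

\begin{lem}\label{lem:AL}
Let $m\geq2$ and let $S\subset\C^N\times\C^m$ be an algebraic set, possibly empty, with the following property.
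\begin{itemize}
\item[$(*)$] For each $z\notin S$ there is a dense set of $v\in\C^m$ for which some polynomial $h_v$ satisfies $\partial_vh_v=0$, $h_v|_S=0$ and $h_v(z)\neq0$.
\end{itemize}
Let $Y_t$ be a continuous path of vertical holomorphic fields on a convex open set $U$ disjoint from $S$. If the flow of $Y_t$ from a compact set $C\subset U$ exists up to time one, then its time one map is a uniform limit on $C$ of vertical automorphisms which fix $S$.
\end{lem}

\Pf
Let $\mathcal G$ be the set of complete vertical polynomial fields vanishing on $S$. Take independent vectors $v,w$ as in $(*)$ and a linear function $\ell(x)$ with $\ell(v)=1$, $\ell(w)=0$. For polynomials $f,g$ with $\partial_vf=\partial_wg=0$ put $\xi=fh_v\partial_v$ and $\zeta=gh_w\partial_w$. Then $\xi,\ell\xi,\zeta,\ell\zeta$ belong to $\mathcal G$, and
$$
[\xi,\ell\zeta]-[\ell\xi,\zeta]=fg\,h_vh_w\,\partial_w .
$$
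The products $fg$ span all polynomials. Hence $\mathfrak g$ contains all polynomial multiples of the fields $h_vh_w\partial_w$. By $(*)$ these fields span the vertical tangent space at every point of $U$, and finitely many suffice on a convex open set $U'\Subset U$. By Cartan's theorem B, $Y_t$ is a combination of them with coefficients holomorphic on $U'$. We approximate the coefficients by polynomials and apply Theorem \ref{thm:flows}.
\EPf

From now until the end of section \ref{sec:model} we suppose $n\geq2$ and put $m=2n-1$. To a 2-form $\beta$ on $\C^m$ we associate the vector field $V$ defined by
\begin{equation}\label{eq:V}
\beta^{n-1}=\iota_V\vol,\qquad \vol=dx_1\wedge\dots\wedge dx_m .
\end{equation}
The form $\beta$ has maximal rank where $V\neq0$, and $\gamma\wedge\beta^{n-1}=\gamma(V)\,\vol$ for any 1-form $\gamma$.

\begin{lem}\label{lem:rank}
Let $L\subset\C^m$ be compact and convex. Let $\beta$ be a family of closed 2-forms, polynomial in $(p,x)$ and of maximal rank on $P\times L$. Then there are families of closed 2-forms $\beta^k$, entire in $(p,x)$ and of maximal rank on $P\times\B_k$, which converge to $\beta$ on a neighborhood of $P\times L$ in $\C^N\times\C^m$.
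\end{lem}

\Pf
We may suppose $0\in L$. Choose compact convex neighborhoods $P^+\subset\C^N$ of $P$ and $L^+$ of $L$ such that $\beta$ has maximal rank on $P^+\times L^+$. Take $q$ with $2(q-1)>\deg\beta$ and put $f_i=x_i^q-x_m^q$ for $i<m$. It is enough to approximate
$$
\tilde\beta=\beta+\epsilon\sum_{i=1}^{n-1}df_{2i-1}\wedge df_{2i},
$$
for small $\epsilon\neq0$, on compact sets in the interior of $P^+\times L^+$.

Let $\tilde V$ be the field associated to $\tilde\beta$ and $S$ its zero set, which misses $P^+\times L^+$. The part of top degree in $x$ of the component $\tilde V_j$ is $c_j\prod_{i\neq j}x_i^{q-1}$, with $c_j$ a nonzero constant. These parts vanish together only where two coordinates vanish. Looking at the hyperplane at infinity, we see that every fiber $S_p$ has dimension at most $m-2$.

We verify $(*)$ at a point $(p,x)\notin S$. The lines through $x$ which meet $S_p$ sweep out a set of dimension at most $m-1$. So for a dense set of $v$ the line $x+\C v$ misses $S_p$ and no coordinate of $v$ is zero. On lines of direction $v$ the polynomial $\tilde V_1$ then has constant nonzero leading coefficient. Hence the projection along $v$ is finite on $S$. Its image is algebraic and does not contain the image of $(p,x)$, which gives $h_v$.

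Choose $\delta\in(0,1)$ with $\delta\B_k\subset L^+$. We apply Lemma \ref{lem:AL} to the field $(\log\delta)\sum x_i\partial_{x_i}$. It gives a vertical automorphism $\Theta$ which fixes $S$ and is as close as we wish to $x\mapsto\delta x$ on a given compact set in the interior of $P^+\times L^+$. The vertical automorphism $\chi(p,x)=\Theta^{-1}(p,\delta x)$ is close to the identity on a slightly smaller set, and $\chi(P\times\B_k)$ misses $S$. We take $\beta^k=\chi^*\tilde\beta$.
\EPf

\section{Construction of a model along a hyperplane}\label{sec:model}

We want to thicken a form $\beta$ of maximal rank to a symplectic form on a product with a whole line. The usual thickening $\beta+d(t\gamma)$ has a Pfaffian of degree $n-1$ in $t$, and the complement of its roots is in general hyperbolic. A special choice of $\gamma$ leaves at most one root.

\begin{lem}\label{lem:model}
Let $\beta$ be a closed holomorphic 2-form on an open set $U\subset\C^m$. Let $\gamma=dh+u\,dg$, with $g,h,u$ holomorphic, and suppose that $\gamma(V)$ has no zeros. Define $\kappa$ and $t$ by
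$$
(n-1)\,\gamma\wedge d\gamma\wedge\beta^{n-2}=\kappa\,\gamma\wedge\beta^{n-1},\qquad
t(x,y)=\frac{e^{\kappa(x)y}-1}{\kappa(x)},
$$
with $t=y$ where $\kappa=0$. Then $\Omega=\beta+d(t\gamma)$ is symplectic on $U\times\C$, and $\Omega=\beta+dy\wedge\gamma$ along $y=0$.
\end{lem}

\Pf
The function $t$ is holomorphic and $t=y+O(y^2)$. As $d\gamma=du\wedge dg$, we have $d\gamma\wedge d\gamma=0$. Therefore
$$
\Omega^n=n\,dt\wedge\gamma\wedge(\beta+t\,d\gamma)^{n-1}
=n(1+\kappa t)\,dt\wedge\gamma\wedge\beta^{n-1}
=n\,e^{2\kappa y}\gamma(V)\,dy\wedge\vol .
$$
\EPf

Such forms $\gamma$ exist whatever the dynamics of $V$.

\begin{lem}\label{lem:gamma}
Let $L\subset\C^m$ be compact and convex. Let $V,V^k$ be vertical fields and $a,a^k$ functions, all entire in $(p,x)$. Suppose that $V\neq0$ on $P\times L$, that $V^k\neq0$ on $P\times\B_k$, and that $V^k\to V$, $a^k\to a$ on a neighborhood of $P\times L$ in $\C^N\times\C^m$. Then there are forms $\gamma=dh+u\,dg$ and $\gamma^k=dh^k+u^kdg$, holomorphic in $(p,x)$ near $P\times L$ and near $P\times\B_k$ respectively, such that
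$$
\gamma(V)=a,\qquad\gamma^k(V^k)=a^k,
$$
and the families $\gamma^k$ converge to $\gamma$ near $L$.
\end{lem}

\Pf
Let $r=N+m+1$ and let $\mathcal P$ be the space of polynomials in $x$ of degree at most $r$. At a point where $V\neq0$, the linear map $g\mapsto(Vg,\dots,V^{r}g)$ from $\mathcal P$ to $\C^r$ is onto. (Here the exponents denote iterated derivatives.) Indeed, the map is triangular on the powers of an affine function $\ell$ with $\ell=0$ and $V\ell\neq0$ at that point. Its kernels form a vector bundle over $\{V\neq0\}$ whose total space has dimension $\dim\mathcal P-1$. So almost every $g\in\mathcal P$ lies in none of these kernels. We fix a $g$ which has this property for $V$ and for every field of the sequence. We write $g_j$ for the $j$-th derivative of $g$ along $V$, and $g_j^k$ for its $j$-th derivative along $V^k$.

By theorem B there are holomorphic functions $u_j$ near $P\times L$ with $\sum_{j=1}^ru_jg_j=a$. For $j\geq2$ and any function $w$ we have $wg_j=V(wg_{j-1})-(Vw)g_{j-1}$. Repeated use of this identity gives $a=Vh+u\,Vg$, where
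\begin{equation}\label{eq:hu}
h=\sum_{j=2}^r\sum_{i=0}^{j-2}\big((-V)^iu_j\big)\,g_{j-1-i},\qquad
u=\sum_{j=1}^r(-V)^{j-1}u_j .
\end{equation}
This defines $\gamma$.

To define $\gamma^k$ by the same formulas we need solutions of $\sum u^k_jg^k_j=a^k$ near $P\times\B_k$ with $u_j^k\to u_j$ near $L$. Fix $w_j$ near $P\times L$ with $\sum w_jg_j=1$. For large $k$ the functions
$$
u_j+\frac{a^k-\sum_iu_ig_i^k}{\sum_iw_ig_i^k}\,w_j
$$
solve this equation near $P\times L^+$, for a fixed compact convex neighborhood $L^+$ of $L$, and they tend to $u_j$. Choose $w_j^k$ near $P\times\B_k$ with $\sum w_j^kg_j^k=1$, and then polynomials $\tilde u_j$ very close to this local solution on $P\times L^+$. The functions $u_j^k=\tilde u_j+(a^k-\sum_i\tilde u_ig_i^k)\,w_j^k$ are as required.
\EPf

We write $(x,y)\in\C^m\times\C$ for the coordinates of $\C^{2n}$.

\begin{prop}\label{prop:slice}
Let $L\subset\C^m$ be compact and convex. Let $\omega$ be a family of closed 2-forms on $\C^{2n}$, polynomial in $(p,x,y)$ and nondegenerate on $P\times L\times\{0\}$. Then there are families $\omega^k$, symplectic near $\B_k\subset\C^{2n}$, which converge to $\omega$ near $L\times\{0\}$.
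\end{prop}

\Pf
Along $y=0$ write $\omega=\beta+dy\wedge\gamma_0$ and let $V$ be given by (\ref{eq:V}). There $\omega^n=n\,a\,dy\wedge\vol$ with $a=\gamma_0(V)$. So $a$ and $V$ have no zeros on $P\times L$. Let $\beta^k$ be given by Lemma \ref{lem:rank}, with associated fields $V^k$. Approximating $\log a$ by polynomials, we get entire functions $a^k$ without zeros which converge to $a$ near $P\times L$.

Lemmas \ref{lem:gamma} and \ref{lem:model} now give symplectic families $\Omega$ on $U\times\C$, for a neighborhood $U$ of $L$, and $\Omega^k$ near $\B_k\times\C$. By the formulas, $\Omega^k\to\Omega$ locally uniformly on $U\times\C$. Moreover $\Omega$ is holomorphic in $p$ near $P$.

We compare $\Omega$ with $\omega$. Write $\Omega-\omega=\theta_y+dy\wedge\nu_y$, where $\theta_y$ and $\nu_y$ do not contain $dy$. This form is closed and $\theta_0=0$, so it equals $d\mu$ with $\mu=\int_0^y\nu_\zeta\,d\zeta$. Put $\omega_s=\omega+s\,d\mu$ for $s\in[0,1]$. Along $y=0$ we have
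$$
\omega_s^n=n\big((1-s)\gamma_0(V)+s\gamma(V)\big)\,dy\wedge\vol=n\,a\,dy\wedge\vol .
$$
Hence $\iota_{Y_s}\omega_s=-\mu$ defines vertical holomorphic fields $Y_s$ on a convex neighborhood of $P\times L\times\{0\}$. They vanish on $y=0$. Their time one map $\phi$ is therefore defined near $P\times L\times\{0\}$, and $\phi^*\Omega=\omega$.

By Lemma \ref{lem:AL} with $S=\emptyset$, there are vertical automorphisms $\Phi_j$ of $\C^N\times\C^{2n}$ converging to $\phi$ near $P\times L\times\{0\}$. Choose $k(j)\geq j$ with $\Phi_j(P\times\B_j)\subset P\times\B_{k(j)}\times\C$. Then $\omega^j=\Phi_j^*\Omega^{k(j)}$ is symplectic near $\B_j$ and converges to $\phi^*\Omega=\omega$ near $L\times\{0\}$.
\EPf

\section{The approximation theorem}\label{sec:runge}

\subsection{Gluing}

A compact set is called Stein if it has a basis of Stein neighborhoods. We recall the splitting lemma of Forstneri\v c (\cite[Theorem 4.1]{F1}, \cite[Theorem 9.7.1]{F2}).

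\begin{thm}\label{thm:split}
Let $A,B$ be compact sets in a complex manifold such that $A\cup B$ is Stein and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let $U$ be a neighborhood of $A\cap B$. There are neighborhoods $A',B',C'$ of $A,B,A\cap B$ with the following property. Every injective holomorphic map $\phi$ on $U$ which is close enough to the identity satisfies $\phi\circ\alpha_A=\alpha_B$ on $C'$, where $\alpha_A,\alpha_B$ are injective holomorphic maps on $A',B'$. These maps depend continuously on $\phi$ and tend to the identity with $\phi$.
\end{thm}

\begin{lem}\label{lem:glue}
Let $A,B$ be compact sets such that $A\cup B$ is Stein and $A\cap B$ is convex in some chart. Let $\omega_A^k$ and $\omega_B^k$ be sequences of symplectic families near $A$ and near $B$, which converge near $A\cap B$ to the same symplectic family. Then there are families $\alpha_A^k,\alpha_B^k$ of holomorphic maps, converging to the identity near $A$ and near $B$, such that $(\alpha_A^k)^*\omega_A^k$ and $(\alpha_B^k)^*\omega_B^k$ together define a symplectic family $\omega^k$ near $A\cup B$.
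\end{lem}

\Pf
On a convex neighborhood of $A\cap B$ the Poincar\'e formula gives $\omega_B^k-\omega_A^k=d\mu^k$ with $\mu^k\to0$. Let $\phi^k$ be the time one map of the fields defined by $\iota_{Y_s}(\omega_A^k+s\,d\mu^k)=-\mu^k$. On a fixed neighborhood $U$ of $A\cap B$ it is injective, tends to the identity and satisfies $(\phi^k)^*\omega_B^k=\omega_A^k$.

Replace $A$ and $B$ by their closed $\epsilon$-neighborhoods in $A\cup B$. The new sets satisfy the separation condition of Theorem \ref{thm:split}, and for small $\epsilon$ their intersection lies in $U$. We obtain $\phi^k\circ\alpha_A^k=\alpha_B^k$, and so $(\alpha_A^k)^*\omega_A^k=(\alpha_B^k)^*\omega_B^k$ near $A\cap B$.
\EPf

No bound on the two sequences is needed away from $A\cap B$. If $\omega_A^k$ converges near a point of $A$, then $\omega^k$ converges to the same limit near that point, and likewise for $B$.

\subsection{Crossing a face}

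\begin{lem}\label{lem:face}
Let $n\geq2$. Let $K'\subset\C^{2n}$ be compact and convex, $\ell$ a real affine function, and $K=K'\cap\{\ell\leq0\}$. Suppose that $K'\subset K+[0,\infty)e$ for a vector $e$ along which $\ell$ is strictly increasing. Then every symplectic family $\omega$ near $K$ is a uniform limit on $P\times K$ of symplectic families near $K'$.
\end{lem}

\Pf
Approximating a primitive of $\omega$, we may suppose that $\omega$ is polynomial in all variables, $p$ included. Choose complex affine coordinates $(x,y)$ such that $\ell=\re y$ and $x$ is constant along $e$. Then $e=(0,\tau)$ with $\re\tau>0$, and we define real coordinates $b,s$ by $y=ib+s\tau$. Put
$$
F=K'\cap\{s=0\},\qquad D=K'\cap\{s\geq0\}.
$$
We may suppose that $F$ is not empty. Each point of $D$ is joined to $K$ by a segment of direction $e$, which lies in $K'$ and meets $F$. Thus
\begin{equation}\label{eq:shadow}
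(x,ib+s\tau)\in D\ \Longrightarrow\ (x,ib)\in F .
\end{equation}

\emph{The slabs.} For each $c$ in the interval $b(F)$, the set $F\cap\{b=c\}$ is a compact convex subset of the complex hyperplane $y=ic$. Proposition \ref{prop:slice} applies to it, and the neighborhood on which it gives convergence contains all nearby slices of $F$. By compactness we can subdivide $b(F)$ by points $b_0\leq\dots\leq b_l$ so that the following holds. Each set $F_j=F\cap\{b_{j-1}\leq b\leq b_j\}$ has a neighborhood $U_j$ on which $\omega$ is symplectic and is the limit, as $k\to\infty$, of families $\omega^{j,k}$ symplectic near $\B_k$. The slabs and the walls are the convex sets
$$
D_j=D\cap\{b_{j-1}\leq b\leq b_j\},\qquad W_j=D\cap\{b=b_j\}.
$$

\emph{Compressing the walls.} Take $T$ larger than $|y|$ and $s$ on $K'$. Let $H$ be the half disc $\{\re y\leq0,\ |y|\leq T\}$ and $I_j=\{ib_j+s\tau:0\leq s\leq T\}$. The union of these sets has connected complement. For $\Lambda>0$, let $f$ be the continuous function on it which is $0$ on $H$ and $-\Lambda s$ on each $I_j$. By Mergelyan's theorem there is a polynomial $\tilde f$ within $\epsilon$ of $f$. Put
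$$
\psi(y)=\int_0^ye^{\tilde f(\zeta)}d\zeta,\qquad\Psi(x,y)=(x,\psi(y)).
$$
Then $\Psi$ is locally biholomorphic on $\C^{2n}$. On $H$ both $\psi-y$ and $\psi'-1$ are $O(\epsilon)$, and on $I_j$ we have $|\psi-\psi(ib_j)|\leq e^\epsilon|\tau|/\Lambda$. We take $\epsilon$ small and $\Lambda$ large. Then $\Psi^*\omega$ is symplectic near $K$ and as close to $\omega$ on $K$ as we wish. Moreover, by (\ref{eq:shadow}),
$$
\Psi(W_{j-1}\cup F_j\cup W_j)\subset U_j .
$$
The map $\Psi$ is now fixed.

\emph{Gluing.} For large $k$ the family $\Psi^*\omega^{j,k}$ is symplectic on a fixed neighborhood of $D_j$. It converges to $\Psi^*\omega$ near $W_{j-1}\cup F_j\cup W_j$. We apply Lemma \ref{lem:glue} to $A=D_1\cup\dots\cup D_j$ and $B=D_{j+1}$, successively for $j=1,\dots,l-1$. Here $A\cup B$ and $A\cap B=W_j$ are convex, and each step preserves the convergence near the faces and the remaining walls. We obtain symplectic families near $D$ which converge to $\Psi^*\omega$ near $F$. Finally we apply the lemma to $A=K$, with the constant sequence $\Psi^*\omega$, and $B=D$. This gives symplectic families near $K'$ which converge to $\Psi^*\omega$ near $K$.
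\EPf

\begin{thm}\label{thm:runge}
Every symplectic family near a compact convex set $K\subset\C^{2n}$ is a uniform limit on $P\times K$ of symplectic families on $\C^{2n}$.
\end{thm}

\Pf
If $n=1$ the form is $e^fdx\wedge dy$ and we approximate $f$. Let $n\geq2$. Enlarging $K$, we may suppose that it is a polytope $\bigcap\{\ell_i\leq0\}$. Given a vector $e$, let $\ell_1,\dots,\ell_q$ be those $\ell_i$ which increase strictly along $e$. The other inequalities hold on $K+[0,1]e$. So the convex sets
$$
K_j=(K+[0,1]e)\cap\{\ell_{j+1}\leq0,\dots,\ell_q\leq0\}
$$
increase from $K_0=K$ to $K_q=K+[0,1]e$. We have $K_{j-1}=K_j\cap\{\ell_j\leq0\}$ and $K_j\subset K_{j-1}+[0,\infty)e$. By Lemma \ref{lem:face}, applied $q$ times, the family is approximated on $K$ by symplectic families near the polytope $K+[0,1]e$.

We repeat this, letting $e$ run cyclically through a real basis of $\C^{2n}$ and its negatives. The resulting polytopes exhaust $\C^{2n}$. If the errors decrease fast enough, the families converge locally uniformly and their limit is nondegenerate on each polytope.
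\EPf

\begin{cor}\label{cor:relative}
Let $C\subset B$ be nonempty compact convex sets in $\C^{2n}$. Let $\omega$ be a symplectic family near $C$ which, for $p$ near $Q$, extends to a symplectic family near $B$. Then there are symplectic families on $\C^{2n}$ which converge to $\omega$ near $C$ for $p\in P$, and near $B$ for $p\in Q$.
\end{cor}

\Pf
After enlarging $C$ and $B$ slightly, it suffices to approximate on these sets, and we may suppose that $0$ is interior to $C$. Let $\delta_t(z)=tz$. Choose a continuous function $t:P\to(0,1]$, equal to $1$ on a neighborhood $Q_1$ of $Q$, such that $\delta_t^*\omega$ is a symplectic family near $B$. Theorem \ref{thm:runge} gives an entire symplectic family $\hat\omega$ close to $\omega$ on $Q_1\times B$.

Put $\omega'=\chi\hat\omega+(1-\chi)\omega$, where $\chi:P\to[0,1]$ is supported in $Q_1$ and equals $1$ on a neighborhood $Q_2$ of $Q$. Choose $R:P\to[1,\infty)$, equal to $1$ outside a compact subset of the interior of $Q_2$, with $B\subset R(p)C$ for $p\in Q$. Then $\delta_R^*\omega'$ is a symplectic family near $C$. We approximate it by Theorem \ref{thm:runge} and pull back by $\delta_{1/R}$. The result is close to $\omega'$ on $R(p)C$ for every $p$.
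\EPf

\section{The Oka principle}\label{sec:oka}

Let $X$ be a Stein manifold of dimension $2n$. Forms are measured with a fixed Hermitian metric.

\begin{thm}\label{thm:main}
Let $K\subset X$ be a compact $\mathcal O(X)$-convex set, possibly empty. Let $\eta$ be a family of closed holomorphic 2-forms and $\sigma$ a family of almost symplectic forms on $X$, with $\sigma=\eta$ on $(P\times K)\cup(Q\times X)$. For every $\epsilon>0$ there is a family $\lambda$ of holomorphic 1-forms on $X$, vanishing for $p\in Q$, such that:
\begin{enumerate}
\item $\omega=\eta+d\lambda$ is symplectic on $X$;
\item $\omega$ is homotopic to $\sigma$ through almost symplectic families, by a homotopy which is fixed for $p\in Q$ and stays within $\epsilon$ of $\eta$ on $P\times K$.
\end{enumerate}
\end{thm}

We keep $\eta$ fixed during the proof. A \emph{solution} over a compact set $A$ is a pair $(\lambda,\sigma)$. Here $\lambda$ is a family of holomorphic 1-forms near $A$ which vanishes for $p$ near $Q$, and $\sigma$ is an almost symplectic family on $X$ which equals $\eta+d\lambda$ near $A$ and equals $\eta$ for $p\in Q$.

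We say that \emph{solutions extend} from $A$ to $A'\supset A$ if the following holds for every solution $(\lambda,\sigma)$ over $A$ and every $\epsilon>0$. There is a solution $(\lambda',\sigma')$ over $A'$ with $|\lambda'-\lambda|<\epsilon$ on $P\times A$, and there is a homotopy from $\sigma$ to $\sigma'$ which is fixed for $p\in Q$ and stays within $\epsilon$ of $\sigma$ on $P\times A$.

It is enough to construct this homotopy over $P\times A'$, ending at $\eta+d\lambda'$. Indeed, nondegeneracy is an open condition, so the homotopy extends to a neighborhood of $A'$ with the same ends, and it can then be cut off in time.

\subsection{The exhaustion}

A compact set $A'$ is a \emph{noncritical extension} of $A$ if $A=\{\rho\leq a\}$ and $A'=\{\rho\leq b\}$, for a smooth strongly plurisubharmonic function $\rho$ near $A'$ with no critical value in $[a,b]$. We use three standard facts (\cite[section 6]{F1}, \cite[3.8, 3.10, 3.11, 5.10, 5.11]{F2}).

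\begin{itemize}
\item[(a)] A noncritical extension is obtained by attaching finitely many convex bumps. A compact set $B$ is a convex bump on $A$ if $(A,B)$ satisfies the hypotheses of Theorem \ref{thm:split} and, in a chart around $B$, the sets $B$ and $A\cap B$ are convex and nonempty.

\item[(b)] Given a neighborhood $U$ of $K$, there is an exhaustion of $X$ by compact sets $X_0\subset X_1\subset\cdots$, with $K\subset X_0\subset U$, in which every step is of one of two kinds. In the first, $X_{i+1}$ is a noncritical extension of $X_i$. In the second, there are a noncritical extension $A$ of $X_i$ and a \emph{handle} $E$ on $A$. This is a closed disc attached to $A$ along its boundary and contained in the real subspace $\R^{2n}$ of a coordinate ball, such that $A\cup E$ is Stein. Moreover, every neighborhood of $A\cup E$ contains a compact set $A_1\supset X_i$ which has a noncritical extension containing $X_{i+1}$.

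\item[(c)] Let $E$ be a handle on $A$. Let $f$ be smooth near $A\cup E$ and holomorphic near $A$, with $\bar\partial f$ vanishing to infinite order on $E$. Then the 1-jet of $f$ on $A\cup E$ is a uniform limit of 1-jets of functions holomorphic near $A\cup E$.
\end{itemize}

Fact (c) is a Mergelyan theorem. It applies also to $(1,0)$-forms, because $T^*X$ is a direct summand of a trivial holomorphic bundle.

\subsection{Bumps and handles}

\begin{lem}\label{lem:bump}
Solutions extend from $A$ to any noncritical extension $A'$ of $A$.
\end{lem}

\Pf
We first construct $\lambda'$, and by (a) it suffices to do so across one bump $B$. Put $C=A\cap B$ and $\omega=\eta+d\lambda$. For $p$ near $Q$ we have $\omega=\eta$, which is symplectic near $B$. Corollary \ref{cor:relative} gives symplectic families $\omega_B^k$ near $B$ which converge to $\omega$ near $C$, and to $\eta$ near $B$ for $p\in Q$. Lemma \ref{lem:glue} glues $\omega$ and $\omega_B^k$ to a symplectic family $\omega^k$ near $A\cup B$. It converges to $\omega$ near $A$, and to $\eta$ near $A\cup B$ for $p\in Q$.

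We need a primitive of $\omega^k-\eta$ close to $\lambda$. Embed $X$ in a Euclidean space and let $\pi$ be a holomorphic retraction of a neighborhood onto $X$. The homotopy formula for the maps $\pi\circ((1-t)\,\mathrm{id}+t\alpha_A^k)$ gives $\omega^k-\omega=d\mu^k$ near $A$, with $\mu^k\to0$. In the chart around $B$, choose families $\lambda^k$ of polynomial 1-forms which converge to $\lambda$ near $C$ and vanish for $p\in Q$. Let $\mathcal I$ be the Poincar\'e operator centered at a point of $C$, and put
$$
\nu^k=\lambda^k+\mathcal I(\omega^k-\eta-d\lambda^k).
$$
Then $d\nu^k=\omega^k-\eta$ near $B$. Also $\nu^k\to\lambda$ near $C$, and $\nu^k\to0$ near $B$ for $p\in Q$.

Near $C$ the form $\lambda+\mu^k-\nu^k$ is closed and tends to zero. So it equals $df^k$ with $f^k\to0$. We solve the additive Cousin problem on $A\cup B$ with a cutoff function and a bounded linear solution operator for $\bar\partial$. This gives $f^k=f_B^k-f_A^k$, with $f_A^k\to0$ near $A$ and $f_B^k\to0$ near $B$. The forms
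$$
\lambda+\mu^k+df_A^k\ \text{ near }A,\qquad \nu^k+df_B^k\ \text{ near }B
$$
agree near $C$ and define $\lambda'$ with $\eta+d\lambda'=\omega^k$. Fix a large $k$. Then $\lambda'$ is close to $\lambda$ near $A$. For $p\in Q$, and hence for $p$ near $Q$, it is small near $A\cup B$. We may therefore multiply it by a cutoff function of $p$, so that it vanishes near $Q$, without losing nondegeneracy or the approximation.

After the last bump we have $\omega'=\eta+d\lambda'$ near $A'$. A small linear homotopy makes $\sigma$ equal to $\omega'$ on $P\times A$. The two are now sections over $P\times A'$ of the bundle of nondegenerate forms which agree on $(P\times A)\cup(Q\times A')$. This set is a strong deformation retract of $P\times A'$, so they are homotopic relative to it.
\EPf

\begin{lem}\label{lem:handle}
If $E$ is a handle on $A$, then solutions extend from $A$ to $A\cup E$.
\end{lem}

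\Pf
Let $W$ be a small neighborhood of $E$ in $\R^{2n}$. A linear homotopy, which changes nothing on $A$, makes $\sigma=\eta$ near $W$ for $p$ near $Q$. At points of $W$, a $(2,0)$-form is the same thing as a 2-form on $TW\otimes\C$. In the coordinate ball write $\eta=d\lambda_0$. We apply Proposition \ref{prop:real} with $F=A\cap W$ and $\lambda^0=\lambda_0+\lambda$. It gives a family $\lambda''$ of smooth complex 1-forms on $W$ such that $\eta+d\lambda''$ is a complex symplectic structure on $W$, homotopic to $\sigma$ relative to $F$ and $Q$. After shrinking $W$, the family $\lambda''$ equals $\lambda$ near $F$ and vanishes for $p$ near $Q$.

For each $p$, extend $\lambda''$ to a smooth $(1,0)$-form near $A\cup E$ which equals $\lambda$ near $A$ and whose $\bar\partial$ vanishes to infinite order on $W$. The 1-jet of this extension on $A\cup E$ is determined by $\lambda$ and $\lambda''$, so it is continuous in $p$. We apply (c) at finitely many values of $p$ and combine the results by a partition of unity on $P$, using the zero form near $Q$. We get a holomorphic family $\lambda'$ near $A\cup E$ whose 1-jet is close to that of $\lambda''$. Then $\eta+d\lambda'$ is symplectic near $A\cup E$. The required homotopy is the one above, followed by the linear homotopy from $\eta+d\lambda''$ to $\eta+d\lambda'$.
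\EPf

\noindent{\em Proof of Theorem \ref{thm:main}}.
A linear homotopy, fixed on $(P\times K)\cup(Q\times X)$, makes $\sigma=\eta$ on a neighborhood $U$ of $K$. Take the exhaustion (b). Then $(0,\sigma)$ is a solution over $X_0$.

Solutions extend from $X_i$ to $X_{i+1}$. For a step of the first kind this is Lemma \ref{lem:bump}. For a step of the second kind we extend to $A$ by Lemma \ref{lem:bump} and to $A\cup E$ by Lemma \ref{lem:handle}. We then restrict to a set $A_1$ and apply Lemma \ref{lem:bump} again.

We obtain solutions $(\lambda_i,\sigma_i)$ over $X_i$, with errors $\epsilon_i$ on $X_i$ which we choose successively. We require $\sum\epsilon_i<\epsilon$. We also require $\sum_{j\geq i}\epsilon_j$ to be smaller than the distance on $P\times X_i$ from $\sigma_i$ to the degenerate forms. Then $\lambda_i$ converges locally uniformly to a holomorphic family $\lambda$ on $X$, and $\eta+d\lambda=\lim\sigma_i$ is nondegenerate. Running the $i$-th homotopy during the interval $[1-2^{-i},1-2^{-i-1}]$ gives a homotopy from $\sigma$ to this limit.
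\EPf

Let $\mathcal S_a(X)$ be the space of symplectic forms on $X$ with class $a\in H^2(X,\C)$, and let $\mathcal A(X)$ be the space of almost symplectic forms. Both have the compact-open topology.

\begin{cor}\label{cor:whe}
For every $a\in H^2(X,\C)$ the inclusion $\mathcal S_a(X)\to\mathcal A(X)$ is a weak homotopy equivalence.
\end{cor}

\Pf
The cohomology of a Stein manifold is computed by holomorphic forms, so the closed holomorphic 2-forms of class $a$ form a nonempty convex set. Let $\sigma:P\to\mathcal A(X)$ send $Q=\partial P$ into $\mathcal S_a(X)$. By coning, $\sigma|_Q$ extends to a family $\eta$ in that convex set. Theorem \ref{thm:main} with $K=\emptyset$ deforms $\sigma$ into $\mathcal S_a(X)$ relative to $\partial P$. As this holds for all $N\geq0$, the corollary follows.
\EPf

\section{Stein manifolds of low dimension}

The existence of a symplectic form is now a question about the topological bundle $TX$. For example, a closed submanifold of a complex Euclidean space with trivial normal bundle is parallelizable (see \cite[section 2]{F1}). So every smooth closed complex hypersurface in $\C^{2n+1}$ has a holomorphic symplectic form in each class of $H^2$. In low dimension the question can be answered for all Stein manifolds.

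\begin{prop}
Let $X$ be a Stein manifold and $a\in H^2(X,\C)$.
\begin{enumerate}
\item If $\dim X$ is $2$ or $4$, then $\mathcal S_a(X)$ is nonempty if and only if the canonical bundle $K_X$ is trivial. In that case its path components are in bijection with $H^1(X,\Z)$.
\item If $\dim X=6$, then $\mathcal S_a(X)$ is nonempty if and only if $c_1(X)=0$ and $c_3(X)=0$ in integral cohomology.
\end{enumerate}
\end{prop}

\Pf
By Corollary \ref{cor:whe} we may replace $\mathcal S_a(X)$ by $\mathcal A(X)$. Recall that $X$ has the homotopy type of a CW complex of real dimension at most $\dim_\C X$.

In dimension two an almost symplectic form is a trivialization of $K_X$. In dimension four, $\sigma\mapsto\sigma^2$ makes the nondegenerate forms a fiber bundle over the complement of the zero section of $K_X$. Its fiber is a smooth affine quadric in $\C^6$, which retracts to $S^5$. So in both cases the homotopy classes of almost symplectic forms are those of trivializations of $K_X$. If there are any, $[X,\C^*]=H^1(X,\Z)$ acts simply transitively on them.

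In dimension six the conditions are necessary, since the integral cohomology of the classifying space of the symplectic group lies in degrees divisible by four. Conversely, for dimension reasons $TX$ is topologically the sum of a trivial bundle and a bundle $T'$ of rank three. The only obstruction to a nowhere zero section of $T'$ is $c_3(T')=c_3(X)=0$. Hence $TX\cong T''\oplus\C^4$ with $T''$ of rank two. As $c_1(X)=0$, the line bundle $\Lambda^2T''$ is trivial. Both summands therefore carry nondegenerate 2-forms.
\EPf

\begin{thebibliography}{ADGWX}

\bibitem[AF]{AF} Alarc\'on, A., Forstneri\v c, F.: Oka-1 manifolds. arXiv:2303.15855.

\bibitem[ADGWX]{ADGWX} An, S., Du, Y.-H., Guo, B., Wang, P.-C., Xie, S.-Y.: Local characterizations of Oka manifolds. arXiv:2610.10475.

\bibitem[AL]{AL} Anders\'en, E., Lempert, L.: On the group of holomorphic automorphisms of $\C^n$. Invent. Math. 110 (1992), 371--388.

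\bibitem[BL]{BL} Buzzard, G., Lu, S.: Algebraic surfaces holomorphically dominable by $\C^2$. Invent. Math. 139 (2000), 617--659.

\bibitem[CE]{CE} Cieliebak, K., Eliashberg, Y.: New applications of symplectic topology in several complex variables. J. Geom. Anal. 31 (2021).

\bibitem[EM]{EM} Eliashberg, Y., Mishachev, N.: Introduction to the h-principle. Graduate Studies in Mathematics 48, American Mathematical Society, 2002.

\bibitem[FV]{FV} Falbel, E., Veloso, J. M.: Flag structures on real 3-manifolds. arXiv:1804.11096.

\bibitem[F1]{F1} Forstneri\v c, F.: Noncritical holomorphic functions on Stein manifolds. Acta Math. 191 (2003), 143--189.

\bibitem[F2]{F2} Forstneri\v c, F.: Stein manifolds and holomorphic mappings. Second edition, Springer, 2017.

\bibitem[F3]{F3} Forstneri\v c, F.: H-principle for complex contact structures on Stein manifolds. J. Symplectic Geom. 18 (2020); arXiv:1810.12943.

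\bibitem[FR]{FR} Forstneri\v c, F., Rosay, J.-P.: Approximation of biholomorphic mappings by automorphisms of $\C^n$. Invent. Math. 112 (1993), 323--349.

\bibitem[GS]{GS} Giraldo, L., S\'anchez Arellano, G.: Local h-principles for partial holomorphic relations. arXiv:2304.07618.

\bibitem[G]{G} Gromov, M.: Partial differential relations. Springer, 1986.

\bibitem[GN]{GN} Gunning, R. C., Narasimhan, R.: Immersion of open Riemann surfaces. Math. Ann. 174 (1967), 103--108.

\bibitem[KK]{KK} Kaliman, S., Kutzschebauch, F.: Criteria for the density property of complex manifolds. Invent. Math. 172 (2008), 71--87.

\bibitem[Ks]{Ks} Kusakabe, Y.: Elliptic characterization and localization of Oka manifolds. Indiana Univ. Math. J. 70 (2021).

\bibitem[Ku]{Ku} Kutzschebauch, F.: Anders\'en--Lempert theory with parameters: a representation theoretic point of view. J. Algebra Appl. 4 (2005).

\bibitem[M]{M} Moser, J.: On the volume elements on a manifold. Trans. Amer. Math. Soc. 120 (1965), 286--294.

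\bibitem[V]{V} Varolin, D.: The density property for complex manifolds and geometric structures. J. Geom. Anal. 11 (2001), 135--160.

\end{thebibliography}
\end{document}
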